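\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\thethm}{\thesection.\Alph{thm}}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Sym}{\operatorname{Sym}}

\title{Volume and tori in symplectic packing above dimension 4}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension $2n\ge 6$ the standard unit sphere has symplectic fillings of arbitrarily large volume. We use them to construct closed symplectic manifolds in which holomorphic tori obstruct the embedding of a ball, although neither the volume nor holomorphic spheres do. We also obtain manifolds which satisfy $c_1\cdot[\Om]^{n-1}>0$ and are not uniruled.
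\end{abstract}

\section{Introduction}

Let $(M^{2n},\Om)$ be a closed symplectic manifold, with volume $\Vol(M,\Om)=\int_M\Om^n/n!$. Write $B(a)=\{z\in\CC^n\mid \pi|z|^2\le a\}$ for the ball of capacity $a$. The packing problem asks which disjoint unions of such balls embed symplectically in $M$.

Volume gives one obstruction. Gromov~\cite{Gr} and McDuff and Polterovich~\cite{MP} found others, which come from holomorphic spheres. Biran~\cite{Bi} proved that for a large class of 4-manifolds, including all rational and ruled ones, there are no more. Curves of high genus exist in these manifolds, but the light cone lemma makes their inequalities redundant. He deduced that these manifolds admit full packings by sufficiently many equal balls whenever a certain homological constant is positive. This stability phenomenon is now known much more generally~\cite{Bi2,BH,BHO,Ed}.

In higher dimensions, Siegel and Yao~\cite{SY} conjectured that packings of a ball are governed by the volume and by Gromov's two ball inequality. A proof has recently appeared in~\cite{OAI}. To our knowledge, every published obstruction to packing a closed manifold by balls comes from the volume or from curves of genus zero. It is therefore natural to ask whether Biran's description of the obstructions holds above dimension 4.

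We show that it fails in every dimension $2n\ge6$. The cause is the absence of any substitute for the light cone lemma. A symplectic manifold can be changed inside an arbitrarily small ball so that its volume becomes arbitrarily large. Such a change removes the volume obstruction but preserves suitable holomorphic curves, and so exposes obstructions which the volume had hidden.

The construction uses a loop of Hamiltonian diffeomorphisms of a toric blow-up of $\CC^{n-1}$. Compactly supported loops with non-zero Calabi invariant are known from work of McDuff~\cite{McD3} and Kislev~\cite{Ki}. The new point is that the Calabi invariant can be made large while the negative part of the Hamiltonian stays bounded outside a distant region. For this we combine the displacement argument of Eliashberg and Polterovich~\cite{EP} with toric displacements in the spirit of McDuff's probes~\cite{McD4}.

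\section{Main results}

\begin{dfn}
A {\em filling of capacity $R$} is a compact connected symplectic manifold $Z$, together with a symplectomorphism from a neighborhood of $\partial Z$ to a neighborhood of $\partial B(R)$ in $B(R)$. If $B(R)$ is symplectically embedded in an open set $U\subset M$, we may remove it and glue in $Z$. We call the result a {\em modification of $M$ inside $U$}.
\end{dfn}

In dimension 4 every filling is a blow-up of the ball~\cite{Gr,McD1}, so its volume is at most that of the ball. Our main theorem shows that there is no bound at all in higher dimensions.

\begin{thm}\label{main}
For every $n\ge3$ and every $V>0$ there is a $2n$-dimensional filling of capacity $1$ whose volume exceeds $V$.
\end{thm}

The proof is in section~\ref{proof}. Any symplectic manifold of finite volume contains finitely many disjoint closed balls which cover half of its volume, by the theorems of Darboux and Vitali. Together with rescaling this gives:

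\begin{cor}\label{cor}
Let $n\ge3$ and $V>0$.

1) Every closed symplectic $2n$-manifold has a modification of volume greater than $V$ inside any given non-empty open set.

2) Some $2n$-dimensional filling of capacity $1$ admits a packing by balls of total volume greater than $V$.
\end{cor}

In dimension 4 the volume obstruction can be recovered from embedded contact homology, an invariant of the boundary~\cite{Hu}. By part 2, no packing obstruction which applies to all fillings of the sphere can do this in higher dimensions.

Our main application answers the question of the introduction.

\begin{thm}\label{tori}
Let $n\ge3$ and $\epsilon,V>0$. There are a closed symplectic $2n$-manifold $(M,\Om)$ and a closed 2-form $\beta$ on $M$ with the following properties.

1) $\Vol(M,\Om)>V$.

2) The class $[\beta]$ vanishes on $\pi_2(M)$, and $\Om+t\beta$ is symplectic for all $t\ge0$. The manifold $(M,\Om+\beta)$ contains $B(a)$ for every $a<1$.

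3) If $B(a)$ embeds symplectically in $(M,\Om)$, then $a\le\frac{n-1}{n}+\epsilon$.
\end{thm}

The forms $\Om$ and $\Om+\beta$ have the same Gromov--Witten invariants and give the same area to every sphere. Hence no genus zero invariant of $M$, or of its blow-up, excludes a ball of capacity less than $1$ from $(M,\Om)$. For large $V$ the volume does not exclude it either. The bound in part 3 comes from a genus one invariant.

Call $(M,\Om)$ {\em uniruled} if some genus zero Gromov--Witten invariant in a non-zero class, with a point insertion, does not vanish. Another ingredient of~\cite{Bi} is the theorem of Liu~\cite{Liu} (see also~\cite{OO}) that a 4-manifold with $c_1\cdot[\Om]>0$ is rational or ruled. Similarly, a projective manifold with $c_1\cdot L^{n-1}>0$ for an ample class $L$ is covered by rational curves~\cite{MM}. Moreover, if two general points are joined by an irreducible curve of degree at most $d$, then $L^n\le d^n$ \cite[Section V.2]{Ko}. The symplectic versions of these statements fail.

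\begin{thm}\label{other}
Let $n\ge3$.

1) There is a closed symplectic $2n$-manifold which satisfies $c_1\cdot[\Om]^{n-1}>0$ and is not uniruled.

2) There are closed symplectic $2n$-manifolds of arbitrarily large volume in which, for every tamed almost complex structure, any two points lie on a connected holomorphic curve of genus zero and area $1$.
\end{thm}

Theorems~\ref{tori} and~\ref{other} are proved in section~\ref{examples}.

\begin{rem}
We do not determine the Gromov width in Theorem~\ref{tori}; we only bound it from above. Also, the symplectic classes in that theorem are not integral. So it does not settle Biran's conjecture~\cite{Bi3} that a closed manifold with integral symplectic class has Gromov width at least $1$.
\end{rem}

\section{Positive loops and Gromov invariants}

We put $S^1=\RR/\mathbb Z$ and define Hamiltonian vector fields by $\iota_{X_H}\omega=dH$. The flow of $H$ is $\phi_H^t$, and $\phi_H=\phi^1_H$. Toric manifolds are normalized so that the moment coordinates of $\CC^n$ are $\pi|z_i|^2$. Symplectic volume then corresponds to Lebesgue measure on the moment polyhedron.

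We start with a standard way of turning a loop into a fibration (compare~\cite{LM}). Let $(F,\omega)$ be a symplectic manifold, and let $H:S^1\times F\to(0,\infty)$ generate a loop. Give $\RR\times S^1\times F$ the form $ds\wedge dt+\omega$. The map
$$(s,t,x)\longmapsto\big(s+H_t(\phi_H^tx),\,t,\,\phi_H^tx\big)$$
is a symplectomorphism. Hence $s-H_t(x)$, like $s$, generates a free circle action. Symplectic cuts~\cite{Le} along the two boundary components of $\{0\le s\le H_t(x)\}$ give a symplectic manifold $X_H$, which is a bundle over $S^2$ with fiber $F$.

The following is immediate from this description.

\begin{lem}\label{loop}
Suppose that $H$ and $H'$ are positive, generate loops, and agree outside a compact set $K\subset F$ which is invariant under both flows. Then $X_H$ and $X_{H'}$ are identified over $F\setminus K$. The volumes of their compact parts over $K$ differ by $\int_0^1\int_F(H_t-H'_t)\,dt$, where $F$ carries its symplectic volume.
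\end{lem}

We also need to move a disc far away at bounded cost.

\begin{lem}\label{far}
There is a constant $C_0$ with the following property. For every $T$ there is a compactly supported Hamiltonian $G$ on $\CC$, with $|G|\le C_0$, such that $\phi_G$ takes the disc $\{\pi|\zeta|^2\le2\}$ into $\{\pi|\zeta|^2>T\}$.
\end{lem}

\begin{proof}
Fix a compactly supported Hamiltonian isotopy which takes the given disc to a disjoint disc. Conjugate it by a compactly supported Hamiltonian diffeomorphism which fixes the first disc pointwise and takes the second into $\{\pi|\zeta|^2>T\}$. Conjugation does not change the range of a Hamiltonian.
\end{proof}

We use three standard properties of Gromov--Witten invariants~\cite{FO,LT}.
\begin{itemize}
\item They do not depend on the tamed almost complex structure $J$ or on the position of the point constraints. They are invariant under symplectic deformation.
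\item A non-zero invariant forces the existence of a $J$-holomorphic stable map satisfying the constraints, for every tamed $J$.
\item If the moduli space consists of finitely many regular embedded curves, near which $J$ is integrable, then the invariant is their number.
\end{itemize}
We also use monotonicity~\cite{Gr}: if $J$ is standard on an embedded ball $B(a)$, then a closed non-constant $J$-holomorphic curve through its center has area at least $a$.

The next lemma says that certain curves survive every small modification, however large its volume.

\begin{lem}\label{persist}
Let $(M_0,\Om_0,J_0)$ be a closed K\"ahler manifold, let $A\in H_2(M_0;\RR)$, and let $p_1,\dots,p_r$ be distinct points. Suppose that the effective 1-cycles of class $A$ through these points are exactly $C_1,\dots,C_k$, where $k\ge1$ and each $C_i$ is a smooth connected curve of genus $g$. Suppose also that their normal bundles satisfy
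$$H^*\big(C_i,N_{C_i}(-p_1-\dots-p_r)\big)=0 .$$
Let $q\notin\bigcup C_i$. Then $q$ has a neighborhood $U$, disjoint from the $C_i$, with the following property. For every modification of $M_0$ inside $U$, the genus $g$ invariant in the class $[C_1]$ with $r$ point insertions is non-zero.
\end{lem}

\begin{proof}
Fix a closed coordinate ball $W$ around $q$ which misses the $C_i$. Let $M_\nu$ be any modifications inside neighborhoods $U_\nu\subset W$ which shrink to $q$. Choose tamed structures $J_\nu$ which equal $J_0$ outside $U_\nu$. Let $u_\nu$ be $J_\nu$-holomorphic stable maps of genus $g$ and class $[C_1]$ through the points $p_j$. We claim that for large $\nu$ the image of $u_\nu$ misses $\partial W$.

Outside $\overline U_\nu$ the image is an effective analytic cycle of area at most $\Om_0(A)$. By Bishop's compactness theorem~\cite{Ch}, after passing to a subsequence these cycles converge in $M_0\setminus\{q\}$, both as currents and locally in the Hausdorff sense. The limit extends over $q$ by the Remmert--Stein theorem, and it passes through the $p_j$.

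Every class in $H^2(M_0;\RR)$ is represented by a form which vanishes near $q$. Such a form extends by zero to $M_\nu$, where it has the same integral over $u_\nu$ as over $C_1$. So the limit has class $A$, and is one of the $C_i$. It misses $\partial W$, which proves the claim.

Since the image of $u_\nu$ is connected, it lies in $M_0\setminus W$. Its image cycle is therefore some $C_i$. The domain has genus $g$, so it is a copy of $C_i$ with constant rational trees attached. Each such tree carries at most one marked point, and stability excludes it.

Thus, for all modifications inside a small enough $U$, the moduli space consists of a non-empty subset of the $C_i$. The vanishing hypothesis says that these curves are regular.
\end{proof}

Finally we fix notation for the change in $c_1\cdot[\Om]^{n-1}$. Let $X'$ and $X$ be symplectic $2n$-manifolds which are identified outside compact domains $X_0'$ and $X_0$. On the closed manifold $Y=X_0'\cup(-X_0)$ the symplectic forms define a class $[\Om]$. The tangent bundles define a complex vector bundle, with first Chern class $c_1$. Put
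$$\gamma(X',X)=\frac1{(n-1)!}\,\big\langle c_1[\Om]^{n-1},[Y]\big\rangle .$$
This is a difference of Chern--Weil integrals, so $\gamma(X'',X)=\gamma(X'',X')+\gamma(X',X)$. Replacing a ball in a closed manifold by a filling $Z$ changes $c_1\cdot[\Om]^{n-1}/(n-1)!$ by $\gamma(Z,B(R))$.

The first Chern class of a toric manifold is dual to its toric boundary. Hence, if $X'$ arises from $X$ by cutting a compact piece off a moment polyhedron, then $\gamma(X',X)$ is the change in the total lattice volume of the facets.

\section{Proof of the main theorem}\label{proof}

It is enough to gain any positive amount of volume. We prove the following statement, whose second inequality is needed for Theorem~\ref{other}.

\begin{thm}\label{gain}
For every $n\ge3$ there is a $2n$-dimensional filling $Z$, of some capacity $R$, with
$$\Vol Z>\Vol B(R)\qquad\text{and}\qquad\gamma(Z,B(R))>0 .$$
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main}]
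Write $\Vol Z=(1+2c)\Vol B(R)$, with $c>0$. Given a filling of capacity $1$, choose finitely many disjoint balls in its interior which cover half of its volume. Replace each of them by a rescaled copy of $Z$. This multiplies the volume by at least $1+c$. Start with $B(1)$ and iterate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gain}]
The plan is as follows. Three toric blow-ups of $\CC^n$ produce a manifold which is fibered over $S^2$ near the exceptional set. They cost a bounded amount of volume. We then twist the fibration by a compactly supported loop whose Calabi invariant is proportional to a large integer $D$. The Hamiltonian of the twist is very negative in some places, and would destroy the symplectic form there. We move these places far out in the fiber, where the sections have enough area to absorb the loss.

Put $m=n-1\ge2$ and $\eta=1/D$, where $D\ge2$ is an integer. Constants called $C$ depend only on $m$.

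\medskip
{\bf Step 1: The fiber and the ambient manifold.}
Let $y_1,\dots,y_m$ be the moment coordinates of $\CC^m$, with moment image the orthant $O$. Put
$$\sigma=y_1+\dots+y_m,\qquad \Pi=\{y\in O\mid \sigma\ge m-1,\ \ \sigma+y_1\ge m-\eta\}.$$
The first inequality blows up the origin with size $m-1$. The second blows up the face $\{y_1=0,\ \sigma=m-1\}$ with size $1-\eta<m-1$. Thus $\Pi$ is the moment polyhedron of a smooth toric manifold $F$, obtained from $\CC^m$ by symplectic cuts for $\sigma$ and $\sigma+y_1$. Over $\{\sigma>m-\eta\}$ it coincides with $\CC^m$.

Let $a>m+2$ be a constant, to be chosen in Step 3 independently of $D$. Put
$$b(y)=a+y_m-y_1-\dots-y_{m-1}.$$
If $x_1,\dots,x_n$ are the moment coordinates of $\CC^n$, consider the unimodular change of variables
$$s=x_1,\qquad y_i=x_{i+2}\ \ (i<m),\qquad y_m=x_1+\dots+x_n-a .$$
Then $x_2=b(y)-s$. So the blow-up of $\CC^n$ of size $a$ has polyhedron $\{y\in O,\ 0\le s\le b(y)\}$.

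Let $X$ be the toric manifold with polyhedron $\{y\in\Pi,\ 0\le s\le b(y)\}$. It is smooth, because the two further cuts take place in $\{\sigma\le m\}$, where $b>0$. It coincides with $\CC^n$ outside a compact set. The volume removed from $\CC^n$ and the number $\gamma(X,\CC^n)$ are bounded independently of $D$.

The function $b$ generates a circle action. The part of $X$ over $F_+=\{b>0\}\subset F$ is the manifold $X_b$ of Lemma~\ref{loop}.

\medskip
{\bf Step 2: The twisting function.}
Choose a smooth function $\chi=\chi(\sigma)$ with values in $[0,1]$, equal to $1$ for $\sigma\le m$ and to $0$ for $\sigma\ge m+\eta$. Put
$$f=\sum_{i=2}^m(y_1-y_i)=my_1-\sigma,\qquad \kappa=\int_\Pi\chi f\,dy .$$

We claim that $\kappa\ge\kappa_0$ for some $\kappa_0>0$ independent of $D$. By symmetry, $f$ has mean zero on each simplex $\{\sigma=\tau\}$ of $O$. Therefore $\kappa$ is minus the integral of $f$ over
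$$\{y\in O\mid m-1\le\sigma\le m-\eta,\ \ y_1\le m-\eta-\sigma\}.$$
On each simplex $f$ is an increasing function of $y_1$. For $m-1<\tau<m-\eta$ the above set meets the simplex in a proper sublevel set of $y_1$ of positive measure. So the integral is negative. It depends continuously on $\eta\in[0,1/2]$, and the claim follows.

Next we locate the region where $\chi f$ is noticeably negative. For $2\le j\le m$ put
$$U_j=\Big\{y_1<1-\eta,\ \ 2y_1+\sum_{i\ne1,j}y_i<m-\eta\Big\}\subset F .$$
Let $w=\sigma+y_1-m+\eta$. The functions $y_i$ $(i\ne j)$ and $w$ are the moment coordinates at a vertex of $\Pi$. The other two facet functions are
$$y_j=w+m-\eta-2y_1-\sum_{i\ne1,j}y_i,\qquad \sigma-(m-1)=w+1-\eta-y_1 .$$
The inequalities which define $U_j$ make both of them positive for every $w\ge0$. Hence
\begin{equation}\label{chart}
U_j\cong Y_j\times\CC
\end{equation}
symplectically, where $Y_j\subset\CC^{m-1}$ is an open toric domain and $w=\pi|\zeta|^2$ on the last factor. On $U_m$ we have $y_m>w$ and $y_1+\dots+y_{m-1}<m$, so
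\begin{equation}\label{room}
b>a-m+w\qquad\text{on }U_m .
\end{equation}

The sets $U_j$ cover the compact set
$$N=\{\sigma\le m+\eta,\ \ f\le-2m\eta\}.$$
Indeed, on $N$ we have $my_1\le m+\eta-2m\eta$, so $y_1<1-\eta$. If $y_j$ is the largest of $y_2,\dots,y_m$, then
$$2y_1+\sum_{i\ne1,j}y_i\le\frac{my_1+(m-2)\sigma}{m-1}\le m+\eta-\frac{2m\eta}{m-1}<m-\eta .$$

Choose smooth functions $k_j(y)$ with $0\le k_j\le m+1$, compactly supported in $U_j\cap\{\sigma<m+1\}$, whose sum is $m+1$ on $N$. On $N$ we have $\chi f\ge-(m+1)$, and elsewhere $\chi f\ge-2m\eta$. Therefore
\begin{equation}\label{lower}
D\Big(\chi f+\sum_jk_j\Big)\ge-2m\qquad\text{on }F .
\end{equation}

\medskip
{\bf Step 3: The loop.}
Functions of $y$ Poisson commute, so
\begin{equation}\label{rel}
\phi_{D\chi f}^{-1}\circ\prod_{j=2}^m\phi_{-Dk_j}\circ\phi_{D(\chi f+\sum k_j)}=\mathrm{id}.
\end{equation}
We shall generate the factors on the left by better Hamiltonians. For this, note that the function
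$$Q_{ij}=\tfrac\pi4|z_i-z_j|^2$$
on $\CC^m$ satisfies $0\le Q_{ij}\le\sigma/2$ and commutes with $\sigma$. Its time-one map interchanges $z_i$ and $z_j$.

\smallskip
{\em The factor $\phi_{D\chi f}^{-1}$.} Put $\psi=\phi_{D\chi y_1}$. Since $D$ is an integer, $\psi$ and all the maps $\phi_{D\chi y_i}$ are the identity outside the shell $\{m\le\sigma\le m+\eta\}$. Multiply $Q_{1i}$ by a cutoff function of $\sigma$ which equals $1$ near the shell and is compactly supported in $(m-\eta,m+1)$. This gives a Hamiltonian on $F$. Its time-one map $\tau_i$ preserves $\sigma$ and interchanges $z_1$ and $z_i$ on the shell. Hence $\phi_{D\chi y_i}=\tau_i\psi\tau_i^{-1}$, and
\begin{equation}\label{comm}
\phi_{D\chi f}^{-1}=\prod_{i=2}^m\tau_i\circ(\psi\tau_i^{-1}\psi^{-1}).
\end{equation}
Each of these $2(m-1)$ factors is generated by a Hamiltonian which is bounded by $C$ and supported in $\{\sigma\le m+1\}$. The integrals of these Hamiltonians cancel in pairs.

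\smallskip
{\em The factors $\phi_{-Dk_j}$.} For $j\ge2$ the function $Q_{jm}$ commutes with both $\sigma$ and $\sigma+y_1$, so it descends to $F$. Multiply it by a cutoff function of $\sigma$ which equals $1$ for $\sigma\le m+1$ and $0$ for $\sigma\ge m+2$. The resulting time-one map takes the support of $k_j$ into $U_m\cap\{\sigma<m+1\}$, where $w<2$. (For $j=m$ it is the identity.)

Fix $T>0$, to be chosen below. In the chart~\eqref{chart} for $U_m$, take the Hamiltonian $G$ of Lemma~\ref{far} on the factor $\CC$. Multiply it by a compactly supported cutoff function on $Y_m$ which equals $1$ near the projection of the transported support. Its time-one map moves that support into $U_m\cap\{w>T\}$.

Let $g_j$ be the composition of these two maps. Then
\begin{equation}\label{conj}
\phi_{-Dk_j}=g_j^{-1}\circ\phi_{-Dk_j\circ g_j^{-1}}\circ g_j .
\end{equation}
This is a product of five time-one maps. Four of their Hamiltonians are bounded by $C$, whatever the value of $T$, and their integrals cancel in pairs. The fifth is at least $-(m+1)D$, is supported in $U_m\cap\{w>T\}$, and has integral $-D\int k_j$.

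\smallskip
{\em Concatenation.} Substituting~\eqref{comm} and~\eqref{conj} in~\eqref{rel} writes the identity as a product of $r=7m-6$ time-one maps. Run the corresponding isotopies one after another. Give each a time interval of length $1/r$, with speed at most $2r$ and speed zero near the endpoints. We obtain a loop, generated by a compactly supported Hamiltonian $L$ on $S^1\times F$ with the following properties.
\begin{itemize}
\item $L_t$ is supported in $\{\sigma\le m+2\}\cup U_m$, where $b\ge a-m-2$.
\item Outside $U_m\cap\{w>T\}$ we have $L_t\ge-2rC$. For the last factor of~\eqref{rel} this is~\eqref{lower}.
\item On $U_m\cap\{w>T\}$ we have $L_t\ge-2r\max\{C,(m+1)D\}$.
\item $\int_0^1\int_FL_t\,dt=D\kappa$.
\end{itemize}
Now fix $a>2rC+m+2$ and $T=2r(m+1)D$. By~\eqref{room}, $L$ is supported in $F_+$ and
$$b+L_t>0\qquad\text{on }F_+ .$$

\medskip
{\bf Step 4: The volume.}
The loop $\phi_b^t\circ\phi_L^t$ on $F_+$ is generated by
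$$H_t=b+L_t\circ\phi_b^{-t}=(b+L_t)\circ\phi_b^{-t}>0 .$$
It agrees with $b$ outside a compact torus-invariant subset of $F_+$. By Lemma~\ref{loop} we may replace $X_b\subset X$ by $X_H$. We get a connected symplectic manifold $X'$ which coincides with $\CC^n$ outside a compact set. Let $Z\subset X'$ be the domain bounded by a large sphere $\partial B(R)$. By Steps 1--3,
$$\Vol Z-\Vol B(R)=D\kappa+O(1)\ge D\kappa_0+O(1),$$
where $O(1)$ is bounded independently of $D$. This is positive for large $D$.

\medskip
{\bf Step 5: The Chern number.}
Since $\gamma(X,\CC^n)=O(1)$, it remains to show that
\begin{equation}\label{chern}
\gamma(X_H,X_b)=(m+1)D\kappa+O(1).
\end{equation}
The left side is computed on a closed manifold $Y$ which fibers over $S^2$. Its fiber is the double of a compact connected domain in $F_+$.

Increasing $a$ adds to $[\Om]$ a multiple of the class pulled back from $S^2$. This does not change $\gamma$, because $c_1[\Om]^{n-2}$ vanishes on the doubled fiber. So for the present computation we may take $a$ as large as we wish.

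We may then also change the loop $\phi_L^t$ by any compactly supported homotopy. Indeed, for large $a$ positivity holds throughout the homotopy. The class $[\Om]$ stays constant, since it is determined by its restriction to a fiber and its value on a section outside the support.

The concatenated path in~\eqref{conj} is homotopic, with fixed endpoints, to $\phi^t_{-Dk_j}$. We may therefore replace $\phi_L^t$ by the loop
$$t\longmapsto\prod_{i=2}^m\big(\tau_i^t\,\psi\,(\tau_i^t)^{-1}\psi^{-1}\big)\circ\phi^t_{D\chi f},$$
where $\tau_i^t$ is the isotopy which defines $\tau_i$, made stationary near $t=0,1$. Near $\{\sigma\le m-\eta\}$ this is the circle action $\phi^t_{Df}$. So in that region $X_H$ is toric, with polyhedron $\{y\in\Pi,\ 0\le s\le b+Df\}$.

The same formula defines a loop on $\CC^m$. Denote the corresponding manifolds by $X_H^0$ and $X_b^0$. For them the doubled fiber can be taken to be $S^{2m}$. As $m\ge2$, every class in $H^2(Y;\RR)$ is then pulled back from $S^2$, and so $\gamma(X_H^0,X_b^0)=0$.

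The manifolds $X_H$ and $X_b$ arise from $X^0_H$ and $X^0_b$ by the two toric cuts which define $\Pi$. Comparing facet volumes gives
$$\gamma(X_H,X_b)=\gamma(X_H,X_H^0)-\gamma(X_b,X_b^0)=D\Big(\int_{\partial\Pi}f-\int_{\partial O}f\Big).$$
Here the integrals are taken in lattice measure, over the parts where $\sigma\le m$.

Put $y^0=(1,\dots,1)$. As $f$ is linear and $f(y^0)=0$, the vector field $f(y)(y-y^0)$ has divergence $(m+1)f$. The facet $\{\sigma+y_1=m-\eta\}$ has lattice distance $1+\eta$ from $y^0$. Every other facet of $\Pi$ or $O$ has lattice distance $1$. Apply the divergence theorem to $\Pi\cap\{\sigma\le m\}$ and to $O\cap\{\sigma\le m\}$, and subtract. The terms on $\{\sigma=m\}$ cancel, and we obtain
$$\int_{\partial\Pi}f-\int_{\partial O}f=(m+1)\kappa+O(\eta).$$
Since $D\eta=1$, this proves~\eqref{chern}. Both inequalities of the theorem therefore hold for large $D$.
\end{proof}

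\section{Examples}\label{examples}

We now insert the fillings of section~\ref{proof} into three K\"ahler manifolds.

\subsection*{Symmetric products of an elliptic curve}

\begin{proof}[Proof of Theorem~\ref{tori}]
Let $E$ be an elliptic curve with a flat area form $\rho$ of total area $1$. Let $M_0=\Sym^nE$, and let $\alpha:M_0\to E$ be the sum map. Its fiber over $0$ is a projective space $P\cong\CC P^{n-1}$.

Translation of divisors defines an unramified covering $P\times E\to M_0$. Its group is the $n$-torsion of $E$, and acts on $P$ by projective transformations. Choose an invariant Fubini--Study form on $P$ for which lines have area $1$. It descends to a closed form $\omega_P$ on $M_0$. The form
$$\Om_0=\omega_P+\epsilon\,\alpha^*\rho$$
is K\"ahler, and over every disc in $E$ it is a product form. Pulling back to $P\times E$ shows that $c_1(M_0)=n[\omega_P]$ in real cohomology.

Let $p=e_1+\dots+e_n\in M_0$, where the points $e_i\in E$ are distinct. Through $p$ pass the $n$ tori
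$$C_i=\Big\{e+\sum_{j\ne i}e_j\ \Big|\ e\in E\Big\}.$$
They are sections of $\alpha$ and have a common class $A$. We check the hypotheses of Lemma~\ref{persist}.

\smallskip
{\em The normal bundle.} Moving the points $e_j$, $j\ne i$, gives $n-1$ sections of $N_{C_i}$, which form a basis wherever $e$ differs from all these points. Near $e=e_j$ use the elementary symmetric functions of the two colliding points as coordinates. In them the $j$-th section has a simple zero, and the others remain independent. Hence
$$N_{C_i}\cong\bigoplus_{j\ne i}\mathcal O(e_j).$$
It follows that $N_{C_i}(-p)\cong\bigoplus_{j\ne i}\mathcal O(e_j-e_i)$ is a sum of non-trivial line bundles of degree zero. So it has no cohomology. It also follows that $c_1(A)=n-1$, whence
$$\Om_0(A)=\frac{n-1}n+\epsilon .$$

\smallskip
{\em The cycles of class $A$.} Let $h$ be the class of the hypersurface of divisors which contain a given point of $E$. Then $h\cdot\Gamma\ge1$ for every irreducible curve $\Gamma\subset M_0$, while $h\cdot A=1$. So an effective cycle of class $A$ is a reduced irreducible curve $\Gamma$. It has degree $1$ under $\alpha$, so it is a section.

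The section corresponds to a divisor in $E\times E$, with coordinates $(t,e)$, which has degree $n$ over $t$ and degree $h\cdot\Gamma=1$ over $e$. This divisor consists of components $\{e=\text{const}\}$ and one graph $\{t=g(e)\}$, with $g$ non-constant. The map which sends $t$ to the sum of the points of $g^{-1}(t)$ is a translate of the dual isogeny, so it has degree $\deg g$. Since $\Gamma$ is a section, $\deg g=1$. Thus $\Gamma=\{e+\Delta\mid e\in E\}$ for a fixed effective divisor $\Delta$ of degree $n-1$. If $\Gamma$ passes through $p$, it is one of the $C_i$.

\smallskip
Choose $q\notin\bigcup C_i$, and let $U$ be the neighborhood given by Lemma~\ref{persist}. Shrink $U$ so that $\alpha(U)$ misses some closed disc $\mathcal D\subset E$. By Corollary~\ref{cor} there is a modification $(M,\Om)$ of $M_0$ inside $U$ with volume greater than $V$. This is part 1.

Choose a non-negative 2-form on $E$, supported in the interior of $\mathcal D$, with integral $1$. Let $\beta$ be its pull-back by $\alpha$, extended by zero over the filling. Its class is pulled back by a continuous map $M\to E$, so it vanishes on $\pi_2(M)$. All the forms $\Om+t\beta$ with $t\ge0$ are symplectic. Over $\mathcal D$, the form $\Om+\beta$ is the product of $\CC P^{n-1}$ with a disc of area greater than $1$. This product contains $B^{2n-2}(a)\times B^2(a)\supset B(a)$ for every $a<1$. This is part 2.

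Finally, suppose that $B(a)$ embeds in $(M,\Om)$. Choose a tamed $J$ which is standard on the ball. By Lemma~\ref{persist} there is a $J$-holomorphic stable map of genus one and class $[C_1]$ through its center. Monotonicity gives $a\le\frac{n-1}n+\epsilon$, which is part 3.
\end{proof}

\begin{rem}
In $M_0$ itself the volume gives $a^n\le n\epsilon$. By the inequality between the arithmetic and geometric means, this already implies $a\le\frac{n-1}n+\epsilon$. So the tori become visible as an obstruction only after the volume has been increased.
\end{rem}

\subsection*{Tori and projective spaces}

\begin{proof}[Proof of Theorem~\ref{other}]
1) Take a flat K\"ahler torus $(T^{2n},\omega)$ large enough to contain the ball $B(R)$ of Theorem~\ref{gain} as a round ball. Replace that ball by $Z$. The resulting manifold $(M,\Om)$ satisfies
$$c_1\cdot[\Om]^{n-1}=(n-1)!\,\gamma(Z,B(R))>0 .$$

For $t\ge1$ perform the same replacement, with the same $R$ and $Z$, in $(T^{2n},t\omega)$. This gives a symplectic deformation $\Om_t$ of $\Om$. The class $[\Om_t]-[\Om]$ is pulled back from the torus, so the area of a spherical class $A$ does not depend on $t$.

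Use an almost complex structure which is standard outside $Z$. For large $t$ the complement of $Z$ contains a standard ball of capacity greater than $\Om(A)$. By monotonicity, no non-constant genus zero stable map of class $A$ passes through its center. Hence all genus zero invariants in a non-zero class with a point insertion vanish.

2) Normalize $\CC P^n$ so that lines have area $1$. Two distinct points lie on a unique line $C$, and $N_C(-p_1-p_2)\cong\mathcal O(-1)^{n-1}$ has no cohomology. Lemma~\ref{persist} therefore applies with $g=0$ and $r=2$. Combine it with part 1 of Corollary~\ref{cor}.
\end{proof}

\end{document}
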